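# Wave Front Sets and the Sekiguchi Correspondence for Symmetric Spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The purpose of this paper is to extend the Barbasch–Vogan conjecture, as a statement about supports, from groups to arbitrary semisimple symmetric spaces. We rely on Kronheimer's description of nilpotent orbits [Kr1] and on the quantization of Hamiltonian flows by sheaves [GKS]. The outcome is an interpretation of Sekiguchi's general correspondence [Se] in representation theory.

That correspondence starts from two commuting involutions $\theta,\theta'$ of a complex semisimple Lie algebra $\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathfrak k'\oplus\mathfrak p'$. They are the Cartan involutions of two real forms $G_{\mathbb R}$, $G'_{\mathbb R}$. Each also defines a symmetric subgroup of the other real form: $H\subset G_{\mathbb R}$ has complexified Lie algebra $\mathfrak k'$, and $H'\subset G'_{\mathbb R}$ has complexified Lie algebra $\mathfrak k$. Sekiguchi matches the nilpotent $H$-orbits in $i\mathfrak g_{\mathbb R}\cap\mathfrak p'$ with the nilpotent $H'$-orbits in $i\mathfrak g'_{\mathbb R}\cap\mathfrak p$.

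When $G_{\mathbb R}/H$ is a group, this is the Kostant–Sekiguchi correspondence. Schmid and Vilonen [SV1, SV2] proved that it takes the wave front cycle of a representation [BV] to its associated cycle, as Barbasch and Vogan had conjectured. The geometry in [SV2] is developed for general pairs of involutions, but we know of no counterpart of the general case in representation theory.

Our main result, theorem 3.3, supplies one. Let $V$ and $V'$ be Harish-Chandra modules for $G_{\mathbb R}$ and $G'_{\mathbb R}$, with a $\mathfrak g$-invariant pairing between them. The elements of $V'$ are then distribution vectors for $G_{\mathbb R}$, and those of $V$ are distribution vectors for $G'_{\mathbb R}$. *We prove that the two resulting wave front sets correspond under the Sekiguchi correspondence.* An $H$-fixed functional $\eta$ on $V$ gives such a pairing, with $V'=U(\mathfrak g)\eta$. In that case the theorem says that Flensted-Jensen's duality [FJ] acts on singularities by the Sekiguchi correspondence.

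The two sides can be of very different difficulty. In §7 we read off the wave front set of $\eta$ from boundary values on the flag manifold of $G'_{\mathbb R}$. As a consequence, for every discrete series representation of $G_{\mathbb R}/H$, the wave front set of the spherical distribution at the origin is the asymptotic cone of the $H$-orbit of the parameter (theorem 7.3). For groups this is a known property of discrete series characters [BV, R].

In the group case $G'_{\mathbb R}$ is complex. There wave front sets of regular holonomic distributions are characteristic varieties [A2], which is how the associated variety enters. In that case [SV1] proves more than we do, since we do not consider multiplicities. For general $H$, the closest results known to us concern coarser invariants. Gourevitch and Sayag [GS] show that the complex orbit attached to the annihilator of a distinguished module meets $\mathfrak h^\perp$. Harris and Weich [HW] determine the wave front set of the whole of $L^2(G_{\mathbb R}/H)$.

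We now indicate the method. Nahm's equations give an action of $SO(3)$ on the nilpotent cone, and Vergne [Ve] recognized the Sekiguchi correspondence as a quarter turn. Chen and Nadler [CN] used hyperkähler rotation on orbit closures in the classical types. The rotation is the flow of a homogeneous Hamiltonian, so approximations to it act on sheaves.

We represent the pairing by a cohomology class on a product of two domains. The first is a thin tube around the real flag manifold of $G_{\mathbb R}$, displaced so as to record a direction in which there is no singularity. The second nearly fills a complexification of the real flag manifold of $G'_{\mathbb R}$. We let the first domain expand along the flow while the second contracts. After a quarter turn the roles are exchanged, and the displacement has passed to the second domain.

Deforming by a Hamiltonian flow is the idea of [SV1, SV2], where a different flow acts on cycles. The use of positive flows to produce morphisms of sheaves comes from [GKS]; see also [Ku].

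Section 2 treats the rotation, and §3 states the theorem. Sections 4–6 prove it, apart from two analytic lemmas, which are established in §8.

## 2. The rotation of the nilpotent cone

Let $G$ be a simply connected complex semisimple group, with Lie algebra $\mathfrak g$, Killing form $B$, and nilpotent cone $\mathcal N$. Fix a compact real form $U$, with conjugation $\tau$, and put
$$\langle\zeta,Z\rangle=\operatorname{Re}B(\zeta,Z),\qquad (\zeta,Z)=-\langle\zeta,\tau Z\rangle,\qquad \|\zeta\|^2=(\zeta,\zeta).$$
Let $\theta,\theta'$ be non-trivial holomorphic involutions of $G$ that commute with each other and with $\tau$. We write $K$ and $G_{\mathbb R}$ for the fixed groups of $\theta$ and $\tau\theta$, and put $K_{\mathbb R}=K\cap U$. The group $H\subset G_{\mathbb R}$ is the connected subgroup with Lie algebra $\mathfrak g_{\mathbb R}\cap\mathfrak k'$. Primes indicate the objects obtained by interchanging $\theta$ and $\theta'$. The two cones to be compared are
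$$\Sigma=\mathcal N\cap i\mathfrak g_{\mathbb R}\cap\mathfrak p',\qquad \Sigma'=\mathcal N\cap i\mathfrak g'_{\mathbb R}\cap\mathfrak p.\tag{2.1}$$
"Homogeneous" will always mean positively homogeneous of degree one.

Let $\mathcal M$ be the set of solutions $T:[0,\infty)\to\mathfrak u^3$ of Nahm's equations
$$\dot T_1=[T_2,T_3],\qquad \dot T_2=[T_3,T_1],\qquad \dot T_3=[T_1,T_2]\tag{2.2}$$
that tend to $0$ at infinity. We topologize it by initial values. The group $SO(3)$ acts on $\mathcal M$ by rotating the three components.

**2.3 Lemma.** *A solution of (2.2) lies in $\mathcal M$ if and only if it is bounded and $T_1+iT_2$, $T_1+iT_3$ are nilpotent. In that case $\|T_1\|=\|T_2\|=\|T_3\|$ and $\|T(s)\|\le(\|T(0)\|^{-1}+cs)^{-1}$, with $c>0$ independent of $T$. The map $T\mapsto T_1(0)+iT_2(0)$ is a homeomorphism $\mathcal M\to\mathcal N$.*

*Proof.* The derivative of $T_1+iT_2$ is $[iT_3,T_1+iT_2]$, so this curve stays in one adjoint orbit. It is therefore nilpotent if it tends to $0$. The same holds for $T_1+iT_3$.

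Conversely, suppose that both are nilpotent. They are isotropic for $B$, which gives the equality of norms. A non-zero nilpotent does not commute with its $\tau$-conjugate, so $\|[T_1,T_2]\|\ge c\|T\|^2$. Thus $f=\|T\|^2$ satisfies $\ddot f=6\|\dot T\|^2\ge cf^2$. If $f$ is bounded, it must decrease to $0$. Integration then gives $\dot f^2\ge cf^3$, and hence the stated bound.

Since $\|\dot T\|\le C\|T\|^2$, there is a lower bound of the same form. As a function of $\log s$, the curve $sT(s)$ is a bounded trajectory of a polynomial gradient field. By Łojasiewicz's theorem it converges, for $T\neq0$, to a non-zero critical point, that is, to a homomorphism $\mathfrak{su}(2)\to\mathfrak u$.

Kronheimer's theorem ([Kr1]; [SV2, 3.7 and §6]) states that the solutions with limit in a given conjugacy class form a manifold, which our map takes diffeomorphically onto the corresponding nilpotent orbit. So the map is a continuous bijection. The uniform bound shows that $\mathcal M$ is closed, and the equality of norms shows that the map is proper. ∎

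We write $T_j(\zeta)$ for the initial values of the solution belonging to $\zeta\in\mathcal N$, and define
$$R_t\zeta=T_1(\zeta)+i\big(\cos t\;T_2(\zeta)+\sin t\;T_3(\zeta)\big),\qquad \kappa=-R_{\pi/2}.\tag{2.4}$$
Then $R_t$ is a continuous, homogeneous, norm preserving flow on $\mathcal N$. It preserves each $G$-orbit, and there it is generated by the smooth vector field $iT_3(\zeta)$. One has $R_t(-\zeta)=-R_{-t}\zeta$, so $\kappa$ is an involution.

**2.5 Lemma.** *The involution $\kappa$ interchanges $\mathcal N\cap i\mathfrak g_{\mathbb R}$ and $\mathcal N\cap\mathfrak p$. If $\zeta\in\mathcal N\cap i\mathfrak g_{\mathbb R}$ is non-zero, then $R_t\zeta\notin\mathfrak p$ for $0\le t<\pi/2$. The same holds with primes. In particular $\kappa\Sigma=\Sigma'$.*

*Proof.* The involution $T\mapsto(-\theta T_1,\theta T_2,-\theta T_3)$ of $\mathcal M$ acts on $\zeta$ as $-\theta\tau$ and on $\kappa\zeta$ as $-\theta$. This gives the first assertion. At a fixed point, $T_1,T_3\in\mathfrak p$ and $T_2\in\mathfrak k$. If $\zeta\ne0$ then $T_2\neq0$, which gives the second. ∎

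Let $e,f,h$ be the standard basis of $\mathfrak{sl}(2,\mathbb R)$. Every non-zero $H$-orbit in $\Sigma$ contains a point $\Phi(ie)$, where $\Phi$ is a real homomorphism compatible with both involutions [SV2, 6.17]. The solution belonging to this point is $\frac1{2(1+s)}\big(\Phi(ie+if),\Phi(e-f),\Phi(ih)\big)$. Hence
$$\kappa\,\Phi(ie)=\tfrac12\Phi(h-ie-if).\tag{2.6}$$
So $\kappa$ induces Sekiguchi's bijection on orbits. Our normalization is the complex conjugate of the one in [SV2, §7], because our distribution vectors belong to contragredient representations.

Next we show that $R_t$ is Hamiltonian across the boundaries of the orbits. Define
$$\rho(\zeta)=\int_0^\infty\|T_3(s)\|^2\,ds.$$
By lemma 2.3, this function is continuous, even, homogeneous, and positive on $\mathcal N-\{0\}$. It is the hyperkähler potential, up to a constant factor.

**2.7 Lemma.** *For $Z\in\mathfrak g$, the derivative $Z\rho(\zeta)=\frac d{dt}\rho(\operatorname{Ad}\exp(tZ)\zeta)|_{t=0}$ exists and equals $-\langle iT_3(\zeta),Z\rangle$.*

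*Proof.* We use Donaldson's variational form of the equations [D]. The function $F(Ug)=\frac14\|\operatorname{Ad}(g)\zeta\|^2$ is convex on the non-positively curved space $U\backslash G$. Given $g_0\in G$, let $T$ be the solution belonging to $\operatorname{Ad}(g_0)\zeta$, and solve $\dot gg^{-1}=iT_3$ with $g(0)=g_0$. Then $x=Ug$ satisfies $\ddot x=\operatorname{grad}F$. Its action $\int_0^\infty(\frac12\|\dot x\|^2+F)\,ds$ equals $\rho(\operatorname{Ad}(g_0)\zeta)$.

Let $x_0,x_1$ be the paths for $g_0=1$ and $g_0=\exp(iZ)$, where $Z\in\mathfrak u$. Join $x_0(s)$ to $x_1(s)$ by geodesics. The action over $[0,L]$ is convex along this homotopy, and its first variation at either end consists of boundary terms. The term at $L$ is $O(L^{-1}\log L)$, since the speeds are $O(1/s)$. Letting $L\to\infty$, we find
$$-(T_3(\zeta),Z)\ \le\ \rho(\operatorname{Ad}\exp(iZ)\zeta)-\rho(\zeta)\ \le\ -\big(T_3(\operatorname{Ad}\exp(iZ)\zeta),Z\big).$$
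The lemma follows from the continuity of $T_3$ and the $U$-invariance of $\rho$. ∎

A smooth homogeneous function $a$ on $\mathfrak g-\{0\}$ generates a flow $\psi_t$ by $\dot\zeta=[\nabla a,\zeta]$, where the gradient is taken with respect to $\langle\ ,\ \rangle$. This flow preserves $G$-orbits, and $\langle\dot\zeta,Z\rangle=-Za(\zeta)$.

**2.8 Proposition.** *There is a sequence of smooth, positive, even, homogeneous functions on $\mathfrak g-\{0\}$ whose flows converge to $R_t$, uniformly on compact subsets of $\mathbb R\times(\mathcal N-\{0\})$.*

*Proof.* For $\chi\in C_c^\infty(G)$, non-negative and of integral $1$, put $(\chi*p)(\zeta)=\int\chi(g)\,p(\operatorname{Ad}(g)\zeta)\,dg$. By lemma 2.7, $Z(\chi*\rho)$ tends to $Z\rho$ locally uniformly on $\mathcal N$ as the support of $\chi$ shrinks to the identity. For fixed $\chi$, the function $Z(\chi*p)$ depends continuously on $p$ in the topology of locally uniform convergence.

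Approximate $\rho$ by smooth, positive, even, homogeneous functions $p$ on $\mathfrak g-\{0\}$. We obtain functions $\chi*p$ whose vector fields converge on $\mathcal N$ to $iT_3$. By the Arzelà–Ascoli theorem, it remains to show that every $C^1$ solution $\zeta(t)$ of $\dot\zeta=iT_3(\zeta)$ in $\mathcal N$, on a compact interval, is a trajectory of $R_t$.

Choose $t_0$ so that the orbit $\mathcal O$ of $\zeta(t_0)$ has maximal dimension. Then the set of $t$ with $\zeta(t)\in\mathcal O$ is open. On its component containing $t_0$ we have $\zeta(t)=R_{t-t_0}\zeta(t_0)$. By continuity this holds on the closure of the component, so the closure also maps to $\mathcal O$. The component is therefore the whole interval. ∎

## 3. Invariant pairings and their wave front sets

Let $V$ be a Harish-Chandra module for $G_{\mathbb R}$, with smooth globalization $V^\infty$ and contragredient $\tilde V$. Let $\eta$ be a continuous functional on $V^\infty$. For $\chi\in C_c^\infty(\mathfrak g_{\mathbb R})$ supported near $0$, and $\zeta\in i\mathfrak g_{\mathbb R}$, put
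$$\eta(\chi,\zeta)=\int\chi(Z)\,e^{-B(\zeta,Z)}\exp(Z)\eta\;dZ\ \in\ \tilde V^\infty.\tag{3.1}$$
A non-zero $\zeta_0\in i\mathfrak g_{\mathbb R}$ lies outside the *wave front set* $\operatorname{WF}(\eta)$ if there is a conic neighborhood of $\zeta_0$ in which $\eta(\chi,\zeta)$ decreases rapidly in $\tilde V^\infty$, for all $\chi$ with sufficiently small support. By convention $0\in\operatorname{WF}(\eta)$. For $D\in U(\mathfrak g)$ one has $\operatorname{WF}(D\eta)\subset\operatorname{WF}(\eta)$.

Now let $V'$ be a Harish-Chandra module for $G'_{\mathbb R}$. Let $\beta:V\times V'\to\mathbb C$ be a bilinear form with $\beta(Zv,v')+\beta(v,Zv')=0$ for all $Z\in\mathfrak g$.

The automatic continuity theorem [BD, BrD] says that an $H$-invariant functional on a Harish-Chandra module extends continuously to the smooth globalization. Each $v'\in V'$ generates a $K'$-module which is a direct summand of a finite dimensional $G$-module. Tensoring $V$ with the latter, we see that $\beta(\cdot,v')$ extends to $V^\infty$. Likewise $\beta(v,\cdot)$ extends to $V'^\infty$. We define
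$$\operatorname{WF}(\beta)=\bigcup_{v'\in V'}\operatorname{WF}(\beta(\cdot,v')),\qquad \operatorname{WF}'(\beta)=\bigcup_{v\in V}\operatorname{WF}(\beta(v,\cdot)).\tag{3.2}$$
The first set is formed with respect to $G_{\mathbb R}$, and the second with respect to $G'_{\mathbb R}$. In each union it suffices to use finitely many generators. Lemma 4.2 will show that $\operatorname{WF}(\beta)$ is a closed union of $H$-orbits in $\Sigma$.

**3.3 Theorem.** *For every invariant pairing $\beta$,*
$$\operatorname{WF}'(\beta)=\kappa\big(\operatorname{WF}(\beta)\big).$$
*Thus a nilpotent $H$-orbit lies in $\operatorname{WF}(\beta)$ if and only if its Sekiguchi image lies in $\operatorname{WF}'(\beta)$.*

## 4. Principal series and tubes

Let $M_{\mathbb R}AN_{\mathbb R}$ be the identity component of a minimal parabolic subgroup of $G_{\mathbb R}$. Let $Q\subset G$ be the complexified parabolic subgroup, and $M,N$ the complexifications of $M_{\mathbb R},N_{\mathbb R}$. We write $\mathfrak a$ for the real Lie algebra of $A$. Put
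$$S=G_{\mathbb R}/M_{\mathbb R}AN_{\mathbb R}=K_{\mathbb R}/M_{\mathbb R},\qquad Y=K/M.$$
The affine variety $Y$ is a complexification of $S$. It is a finite cover of the open $K$-orbit in $G/Q$, so $\mathfrak g$ acts on it by holomorphic vector fields.

A finite dimensional representation $E$ of $M_{\mathbb R}AN_{\mathbb R}$ defines a holomorphic bundle $\mathbf E$ on $Y$, on whose sections $\mathfrak g$ acts. Let $\mathbf F$ be the tensor product of $\mathbf E^*$ with the canonical bundle. The algebraic sections of $\mathbf F$ form a Harish-Chandra module $I$, and $I^\infty=C^\infty(S,\mathbf F)$.

By Casselman's subrepresentation theorem, every Harish-Chandra module is a quotient of such an $I$. Pulling back a functional does not change its wave front set, because $\tilde V^\infty\to\tilde I^\infty$ is a closed embedding [W]. *We may therefore assume that $V=I$ and $V'=I'$.*

Define the moment map on the real cotangent bundle by
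$$\mu:T^*Y\to\mathcal N,\qquad \langle\mu(\xi),Z\rangle=\xi(Z_y)\quad(\xi\in T_y^*Y).\tag{4.1}$$
It is injective on fibers, and it maps $T^*_SY$ into $i\mathfrak g_{\mathbb R}$. We identify a conormal vector with the imaginary covector on $S$ of whose complex linear extension it is the real part. The ordinary analytic wave front set $\operatorname{wf}u$ of a distribution $u$ on $S$ then lies in $T^*_SY-\{0\}$. With this convention, a boundary value from the side of a normal vector $v$ has wave front set in $\{\xi(v)\ge0\}$.

**4.2 Lemma.** *Let $u=\beta(\cdot,f)$, with $f\in I'$. Then $\operatorname{WF}(u)=\mu(\operatorname{wf}u)\cup\{0\}$. The set $\operatorname{WF}(\beta)$ is a closed $H$-invariant subcone of $\Sigma$.*

*Proof.* Lifted to $G_{\mathbb R}$, the distribution $u$ is finite under $K'$ on the left and under a Borel subalgebra on the right. Since $K'$ has finitely many orbits on the flag variety, $u$ solves a regular holonomic system. By Andronikof's theorem [A1], its smooth and analytic wave front sets agree.

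Over $Z=0$, the distribution $u(\exp(-Z)x)$ on $\mathfrak g_{\mathbb R}\times S$ has wave front set $\{(\mu(\xi),\xi):\xi\in\operatorname{wf}u\}$. Here $\mu(\xi)\neq0$, and (3.1) is the localized Fourier transform in $Z$, with values in $C^\infty(S,\mathbf E)$. This proves the first assertion.

Finally, $I'$ is generated by a finite dimensional $K'$-stable subspace. The corresponding distributions span an $H$-stable space and satisfy a first order system for $\mathfrak k'$. Hence $\operatorname{WF}(\beta)$ is $H$-invariant and contained in $\mathfrak p'$. ∎

Give $Y$ the metric with $\|\xi\|=\|\mu(\xi)\|$, and let $r$ denote the distance from $S$. To $Z\in\mathfrak g$ and $c>0$ we attach a family of tubes and a homogeneous function:
$$\Omega_s=\exp(sZ)\{r<cs\},\qquad b(\zeta)=\langle\zeta,Z\rangle+c\|\zeta\|.\tag{4.3}$$
Here $s>0$ is small, and $\exp(sZ)$ is the local flow of $Z$. The tubes are Stein, since $r^2$ is strictly plurisubharmonic near $S$. They need not contain $S$. We say that a functional on $I$ is *carried* by an open set if it is bounded by a multiple of the supremum norm on a compact subset of that set.

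**4.4 Lemma.** *Let $u$ be a distribution section of $\mathbf E$ on $S$.*

*a) If $b\circ\mu>0$ on $\operatorname{wf}u$, then $u$ is carried by $\Omega_s$ for all small $s$.*

*b) Suppose that $b(\zeta_0)<0$. There is $s_0>0$, independent of $u$, such that $\zeta_0\notin\mu(\operatorname{wf}u)$ whenever $u$ is carried by $\Omega_s$ for some $s<s_0$.*

The second lemma lets us pass from generators to the whole module. Let $\Delta\ge0$ be the Casimir operator of $K_{\mathbb R}$, and give $I$ a $K_{\mathbb R}$-invariant $L^2$ norm. Let $Z_1,\dots,Z_d$ be an orthonormal basis of $\mathfrak p\cap\mathfrak g_{\mathbb R}$. We write $Z_J$ for a word in this basis, of length $|J|$.

**4.5 Lemma.** *There are a finite dimensional subspace $I_0\subset I$ and a constant $C$ with the following property. Every $K$-isotypic $f\in I$, with $\Delta f=\lambda^2f$ and $\lambda\ge 0$, can be written as*
$$f=\sum_{|J|\le C\lambda}Z_Jf_J,\qquad f_J\in I_0,\qquad \sum_{|J|=m}\|f_J\|\le\frac{C^m}{m!}\|f\|.$$

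Both lemmas are proved in §8. The second is an estimate of Paley–Wiener type; compare [GKKS].

**4.6 Proposition.** *Suppose that $b>0$ on $\operatorname{WF}(\beta)-\{0\}$. For all small $s$, the pairing $\beta$ extends to a continuous $\mathfrak g$-invariant functional on $\mathcal O(\Omega_s\times Y',\mathbf F\boxtimes\mathbf F')$.*

*Proof.* Apply lemma 4.5 to $I'$. By lemma 4.4a, for small $s$ there is a compact set $D_0\subset\Omega_s$ such that $|\beta(\varphi,f)|\le C\|f\|\sup_{D_0}|\varphi|$ for $f\in I_0'$. Let $D$ be a compact neighborhood of $D_0$ in $\Omega_s$. Cauchy's inequalities give $\sup_{D_0}|Z_J\varphi|\le C^m m!\sup_D|\varphi|$ for $|J|=m$. Using the invariance of $\beta$, we obtain for every isotypic $f\in I'$
$$|\beta(\varphi,f)|\le Ce^{C\lambda}\|f\|\sup\nolimits_D|\varphi|.$$
The isotypic components of a holomorphic section on $Y'$ decay at any prescribed exponential rate, with bounds given by the supremum on a large compact set $D'$. Summing over $K'$-types, we find $|\beta(\varphi,f)|\le C\sup_D|\varphi|\sup_{D'}|f|$ for all $\varphi\in I$ and $f\in I'$.

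It remains to check that $I$ is dense in $\mathcal O(\Omega_s,\mathbf F)$. For a small fixed $r_0$, the set $\Omega_s$ is Runge in $\exp(sZ)\{r<r_0\}$, and the latter contains a fixed neighborhood of $S$. Embed $Y$ as a closed subvariety of some $\mathbb C^n$, with $S\subset\mathbb R^n$. Then $S$ has arbitrarily small polynomially convex neighborhoods, and the Oka–Weil theorem gives the density. The extension of $\beta$ is invariant by continuity. ∎

## 5. Families of sheaves

We use the microsupport $\operatorname{SS}$ of Kashiwara and Schapira [KS]. No constructibility is assumed.

The bundle $\mathbf E$ need not extend to $G/Q$. We therefore work on the compact manifold $X=G/MAN$, which is a torus bundle over $G/Q$. The map
$$\varpi:Y\times i\mathfrak a\to X,\qquad (kM,Z)\mapsto k\exp(Z)MAN,$$
is a covering of the inverse image of the open $K$-orbit. For an open set $\Omega\subset Y$ we put $[\Omega]=\varpi_!\mathbb C_{\Omega\times i\mathfrak a}$.

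Formula (4.1) also defines $\mu:T^*X\to\mathfrak g$, again injective on fibers. At the base point its image is $i\mathfrak a+\mathfrak n$. Hence the covectors with nilpotent moment are exactly those pulled back from $G/Q$. The sheaf $[Y]$ is equivariant for $K\times i\mathfrak a$, so $\mu(\operatorname{SS}[Y])\subset\mathcal N\cap\mathfrak p$.

Let $\mathcal E$ be the sheaf on $X\times X'$ whose sections are the holomorphic $E\otimes E'$-valued functions, on the corresponding open subsets of $G\times G$, that are equivariant for the right action of $\mathfrak q\oplus\mathfrak q'$. Since $E$ is a representation of $MAN$, this sheaf is locally the inverse image of a free $\mathcal O$-module on $G/Q\times G/Q'$. Its pullback by $\varpi\times\varpi'$ is the inverse image of $\mathcal O(\mathbf E\boxtimes\mathbf E')$, compatibly with the action of $\mathfrak g\oplus\mathfrak g$.

Let $\mathcal K=\operatorname{Hom}(\wedge^\bullet\mathfrak g,\mathcal E)$ be the standard cochain complex for the diagonal action of $\mathfrak g$. Its symbol complex is the Koszul complex of $\mu+\mu'$. By [KS, 11.3.3],
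$$\operatorname{SS}(\mathcal K)\subset\{(\xi,\xi'):\mu(\xi)+\mu'(\xi')=0\}.\tag{5.1}$$

For $\mathcal A\in D^b(X)$ and $\mathcal A'\in D^b(X')$ we define
$$P(\mathcal A,\mathcal A')=H^{n}\big(X\times X',(\mathcal A\boxtimes\mathcal A')\otimes\mathcal K\big),\qquad n=\dim_{\mathbb C}(Y\times Y')+\dim\mathfrak a+\dim\mathfrak a'.\tag{5.2}$$
By the projection formula, $P([\Omega],[\Omega'])$ is the compactly supported cohomology of $\operatorname{Hom}(\wedge^\bullet\mathfrak g,\mathcal O(\mathbf E\boxtimes\mathbf E'))$ on $\Omega\times\Omega'$, in degree $\dim_{\mathbb C}(Y\times Y')$. It commutes with increasing unions. If $\Omega$ and $\Omega'$ are Stein, Serre duality identifies it with the space of continuous invariant functionals on $\mathcal O(\Omega\times\Omega',\mathbf F\boxtimes\mathbf F')$. By proposition 4.6, $\beta$ defines a class in $P([Y],[Y'])$.

A *marking* of $\mathcal A$ is a morphism $\mathcal A\to[Y]$. Each $[\Omega]$ has a tautological marking. A pair of marked sheaves *carries* $\beta$ if the class of $\beta$ lies in the image of $P(\mathcal A,\mathcal A')\to P([Y],[Y'])$.

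**5.3 Definition.** A *family* over an open interval $J$, with Hamiltonian $a_s$, is an object $\mathcal A\in D^b(X\times J)$ such that
$$\mu(\xi)\in\mathcal N\quad\text{and}\quad\sigma=-a_s(\mu(\xi))\qquad\text{for all }(\xi;s,\sigma)\in\operatorname{SS}(\mathcal A).$$
Here $a_s(\zeta)$ is continuous, and homogeneous in $\zeta$. The non-zero values $\mu(\xi)$ that occur are the *directions* at time $s$. The family is *admissible* if no direction lies in $\mathfrak p$. A marking of the family is a morphism $\mathcal A\to[Y]\boxtimes\mathbb C_J$.

A family over a compact interval means one over a slightly larger open interval. For a single sheaf, the directions are the non-zero elements of $\mu(\operatorname{SS})$. An affine change of parameter multiplies the Hamiltonian by the slope. We need two constructions.

First, the tubes (4.3) form a family $\{[\Omega_s]\}$. Their boundary is given by $r(\exp(-sZ)y)=cs$, and the microsupport consists of the outward conormals and part of the zero section. The Hamiltonian is therefore
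$$b_s(\zeta)=\langle\zeta,Z\rangle+c\,\|\operatorname{Ad}\exp(-sZ)\zeta\|.\tag{5.4}$$
As $s\to0$, the function $b_s$ tends to $b$, and the unit directions approach $\mathcal N\cap i\mathfrak g_{\mathbb R}$.

Second, let $a$ be a smooth homogeneous function on $\mathfrak g-\{0\}$, with flow $\psi_t$. The Hamiltonian flow $\tilde\psi_t$ of $a\circ\mu$ on $T^*X-\{0\}$ satisfies $\mu\circ\tilde\psi_t=\psi_t\circ\mu$. By [GKS, theorem 3.7] there is a locally bounded kernel on $X\times X\times\mathbb R$ that restricts to the constant sheaf of the diagonal at $t=0$, and whose microsupport outside the zero section lies in
$$\{(\tilde\psi_t\xi,-\xi;\,t,-a(\mu(\xi)))\}.$$
Let $\Psi_t$ denote the resulting functors. The estimate for compositions of kernels [GKS, §1] has two consequences.

- If $\mathcal A$ has nilpotent directions, then $\{\Psi_t\mathcal A\}_t$ is a family with Hamiltonian $a$. Its directions at time $t$ are $\psi_t$-images of those of $\mathcal A$.
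- For fixed $t$, the functor $\Psi_t$ takes a family with Hamiltonian $b_s$ to one with Hamiltonian $b_s\circ\psi_{-t}$, and it moves the directions by $\psi_t$.

The next two lemmas are standard in microlocal sheaf theory. We include the short proofs.

**5.5 Lemma.** *Let $\mathcal F$ be a complex on $X\times J$, or on $J$, with microsupport in $\{\sigma\le0\}$. For $s_0\le s_1$ there is a morphism $\mathcal F_{s_0}\to\mathcal F_{s_1}$, functorial in $\mathcal F$. It is the identity when $\mathcal F$ is constant along $J$.*

*Proof.* The restriction of $\mathcal F$ to a line $\{x\}\times J$ has microsupport in $\{\sigma\le0\}$ [KS, 6.4.4]. So does its tensor product with $\mathbb C_{(s_0,s_1]}$ [KS, 5.4.14]. This product has compact support, so it has no cohomology, by the microlocal Morse lemma. Hence the direct image on $X$ of $\mathcal F|_{X\times[s_0,s_1]}$ restricts isomorphically to $\mathcal F_{s_0}$. Compose the inverse with the restriction to $\mathcal F_{s_1}$. ∎

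**5.6 Lemma.** *If $\mathcal A$ is an admissible family, every marking of a member $\mathcal A_s$ extends uniquely to the family.*

*Proof.* Put $\mathcal G=[Y]\boxtimes\mathbb C_J$. The microsupports of $\mathcal A$ and $\mathcal G$ meet only in the zero section. By [KS, 5.4.14, 5.4.4], the direct image $\mathcal L$ of $R\mathcal Hom(\mathcal A,\mathcal G)$ on $J$ has microsupport in the zero section. So $\mathcal L$ is constant.

Let $J_\pm$ be the components of $J-\{s\}$. Then $[Y]\boxtimes\mathbb C_{J_\pm}\simeq R\Gamma_{X\times\bar J_\pm}\mathcal G$, and therefore
$$R\operatorname{Hom}(\mathcal A,[Y]\boxtimes\mathbb C_{J_\pm})=R\Gamma_{\bar J_\pm}(J,\mathcal L)=0.$$
It follows that restriction gives $\operatorname{Hom}(\mathcal A,\mathcal G)\simeq\operatorname{Hom}(\mathcal A,\mathcal G_{X\times\{s\}})=\operatorname{Hom}(\mathcal A_s,[Y])$. ∎

**5.7 Proposition.** *Let $\mathcal A,\mathcal A'$ be marked families on $X,X'$ over $[0,1]$, with Hamiltonians $a_s,a'_s$. Suppose that*
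$$a_s(\zeta)+a'_s(-\zeta)>0$$
*whenever $\zeta$ is a direction of $\mathcal A$ and $-\zeta$ is a direction of $\mathcal A'$ at time $s$. If $(\mathcal A_0,\mathcal A'_0)$ carries $\beta$, then so does $(\mathcal A_1,\mathcal A'_1)$.*

*Proof.* By compactness, the hypothesis holds on an open interval $J\supset[0,1]$. Let $\mathcal B$ be the tensor product of the pullbacks of $\mathcal A$ and $\mathcal A'$ to $X\times X'\times J$. On its microsupport,
$$\sigma=-a_s(\mu(\xi))-a'_s(\mu'(\xi')).$$
So a non-zero point of $\operatorname{SS}(\mathcal B)$ with $\mu(\xi)+\mu'(\xi')=0$ has $\sigma<0$.

By (5.1), the tensor product of $\mathcal B$ with the pullback of $\mathcal K$ is non-characteristic. By [KS, 5.4.14, 5.4.4], its direct image $\mathcal H$ on $J$ has microsupport in $\{\sigma\le0\}$. By proper base change, $H^n(\mathcal H_s)=P(\mathcal A_s,\mathcal A'_s)$.

The markings map $\mathcal H$ to a constant complex whose cohomology in degree $n$ is $P([Y],[Y'])$. Lemma 5.5 now gives a map $P(\mathcal A_0,\mathcal A_0')\to P(\mathcal A_1,\mathcal A_1')$ that commutes with the maps to $P([Y],[Y'])$. ∎

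## 6. Proof of the theorem

Let $\zeta_0\in\Sigma$ be a unit vector outside $\operatorname{WF}(\beta)$, and put $\zeta_0'=\kappa\zeta_0$. By symmetry, it suffices to prove that $\zeta_0'\notin\operatorname{WF}'(\beta)$.

*The two families of tubes.* Choose $\alpha>1$ so close to $1$ that
$$b(\zeta)=\|\zeta\|-\alpha(\zeta,\zeta_0)$$
is positive on $\operatorname{WF}(\beta)-\{0\}$. Put
$$b'(\zeta)=c\|\zeta\|-\big(c+\tfrac{\alpha-1}2\big)(\zeta,\zeta_0').$$
Then $b'(\zeta_0')<0$. For large $c$ we also have
$$b'(\kappa\zeta)>b(\zeta)\qquad(\zeta\in\mathcal N-\{0\}).\tag{6.1}$$
Indeed, for unit vectors $b'(\kappa\zeta)\ge c\,(1-(\kappa\zeta,\zeta'_0))-\frac{\alpha-1}2$. This gives (6.1) on a neighborhood of $\zeta_0$ that does not depend on $c$. Elsewhere it holds once $c$ is large.

Both $b$ and $b'$ have the form (4.3). Let $\Omega_s\subset Y$ and $\Omega'_s\subset Y'$ be the corresponding tubes. Fix $L$ so that, for small $\delta$, the tube $\Omega^+=\{r<L\delta\}$ contains all $\Omega_s$ with $s\le2\delta$. Define $\Omega'^+$ in the same way.

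*The choice of $\delta$.* We take $\delta>0$ so small that the following hold.

1. Proposition 4.6 applies to $\Omega_\delta$, and lemma 4.4b applies to $\Omega'_\delta$ and $\zeta'_0$.
2. $b'_{s'}(\kappa\zeta)>b_s(\zeta)$ for all $\zeta\in\mathcal N-\{0\}$ and $s,s'\in[0,\delta]$.
3. For $0\le t\le\pi/4$, the flow $R_t$ takes no direction of $[\Omega^+]$, or of the family $\{[\Omega_s]\}_{0<s\le\delta}$, into $\mathfrak p$. The same holds with primes.

Condition 2 can be arranged by (5.4) and (6.1), and condition 3 by lemma 2.5.

By condition 1, the pair $([\Omega_\delta],[Y'])$ carries $\beta$. The manifold $Y'$ is a vector bundle over $S'$ [Mo]. Hence there is a relatively compact open disc bundle $D'\supset\Omega'^+$ such that
$$([\Omega_\delta],[D'])\quad\text{carries }\beta.\tag{6.2}$$
Since $K'$ acts transitively on $Y'$, no non-zero covector of $Y'$ has its moment in $\mathfrak p'$. So there is an open cone $\mathcal U\supset\mathfrak p'-\{0\}$ that contains no moment of a covector over the compact set $\overline{D'}$.

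*The choice of the flow.* For $\varepsilon>0$ put
$$t_0=\pi/2-3\varepsilon,\qquad t_1=\pi/4-\varepsilon,\qquad t_2=\pi/2-\varepsilon.$$
We choose in turn a small $\varepsilon$, a small $\delta_0\in(0,\delta)$, and a function $a$ from proposition 2.8 whose flow $\psi_t$ is close to $R_t$. This can be done so that condition 3 holds with $\psi_t$ in place of $R_t$, and so that in addition:

4. If $\zeta,\zeta'\in\mathcal N-\{0\}$ and $\psi_{t_1}\zeta+\psi_{t_1}\zeta'=0$, then $b'_{s'}(\zeta')>b_s(\zeta)$ for all $s,s'\in[0,\delta]$.
5. The map $\psi_{t_0}$ takes the directions of $[\Omega'_{\delta_0}]$ into $\mathcal U$.
6. The families $\{\Psi_t[\Omega_{\delta_0}]\}$ and $\{\Psi_t[\Omega'_{\delta_0}]\}$ are admissible for $0\le t\le t_2$.

For condition 4, note that $R_{\pi/4}\zeta+R_{\pi/4}\zeta'=0$ means $\zeta'=\kappa\zeta$, and use condition 2 and compactness. Conditions 5 and 6 follow from lemma 2.5.

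Write $\mathcal A(t,s)=\Psi_t[\Omega_s]$. We use it for $0\le t\le t_1$ and $\delta_0\le s\le\delta$, and for $0\le t\le t_2$ and $s=\delta_0$. We mark it by extending the tautological marking in the variable $t$, as in lemma 5.6. By the uniqueness in that lemma, the marking of $\mathcal A(t_1,s)$ factors as
$$\mathcal A(t_1,s)\to\Psi_{t_1}[\Omega^+]\to[Y].$$
These markings therefore come from a marking of the family $\{\mathcal A(t_1,s)\}_s$. Define $\mathcal A'(t,s)$ in the same way.

*The first pair.* Since $a>0$, lemma 5.5 gives a morphism $[\Omega'_{\delta_0}]\to\mathcal A'(t_0,\delta_0)$ compatible with the markings. We claim that it extends to $[D']$, still compatibly with the markings.

For any complex $\mathcal F$ on $X'$ we have $\operatorname{Hom}([D'],\mathcal F)=H^0(D'\times i\mathfrak a',\varpi'^{-1}\mathcal F)$. The inclusion $\Omega'_{\delta_0}\subset D'$ is a homotopy equivalence. So restriction to $[\Omega'_{\delta_0}]$ is bijective whenever $\varpi'^{-1}\mathcal F$ has locally constant cohomology over $D'\times i\mathfrak a'$. This is true of $\mathcal F=[Y']$. It is also true of $\mathcal F=\mathcal A'(t_0,\delta_0)$, whose microsupport there lies in the zero section, by condition 5. The claim follows.

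In view of (6.2), the first of the following four pairs carries $\beta$:
$$\begin{aligned}
&\big(\mathcal A(0,\delta),\ \mathcal A'(t_0,\delta_0)\big),&\qquad&\big(\mathcal A(t_1,\delta),\ \mathcal A'(t_1,\delta_0)\big),\\
&\big(\mathcal A(t_1,\delta_0),\ \mathcal A'(t_1,\delta)\big),&&\big(\mathcal A(t_2,\delta_0),\ \mathcal A'(0,\delta)\big).
\end{aligned}\tag{6.3}$$

*Propagation.* We join each pair in (6.3) to the next by varying the parameters linearly, and we check the hypothesis of proposition 5.7. Recall that $a$ is even and positive.

- From the first pair to the second, the sum of the Hamiltonians is $\big(t_1-(t_0-t_1)\big)a=\varepsilon a>0$.
- From the second to the third, write the two opposite directions as $\psi_{t_1}\zeta$ and $\psi_{t_1}\zeta'$. The sum is $(\delta-\delta_0)\big(b'_{s'}(\zeta')-b_s(\zeta)\big)$, which is positive by condition 4.
- From the third to the fourth, the sum is $\big((t_2-t_1)-t_1\big)a=\varepsilon a>0$.

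So the last pair carries $\beta$. Applying the marking of $\mathcal A(t_2,\delta_0)$, we see that $([Y],[\Omega'_\delta])$ carries $\beta$. Both $Y$ and $\Omega'_\delta$ are Stein, so $\beta$ is continuous on $\mathcal O(Y\times\Omega'_\delta,\mathbf F\boxtimes\mathbf F')$.

In particular, for every $\varphi\in I$, the distribution $\beta(\varphi,\cdot)$ is carried by $\Omega'_\delta$. Lemmas 4.4b and 4.2 give $\zeta_0'\notin\operatorname{WF}'(\beta)$. This completes the proof of theorem 3.3. ∎

## 7. Symmetric spaces

Let $V$ be a Harish-Chandra module of joint eigenfunctions of the invariant differential operators on $G_{\mathbb R}/H$. Let $\eta$ be evaluation at the base point.

Flensted-Jensen's duality [FJ] assigns to each $f\in V$ the $H'$-finite eigenfunction on $G'_{\mathbb R}/K'_{\mathbb R}$ with the same Taylor series at the base point. For a suitable choice of the eigenvalue parameter in its Weyl group orbit, this function is the Poisson transform of a unique hyperfunction $u_f$ on the real flag manifold of $G'_{\mathbb R}$ [K+]. The same choice makes the spherical vector $f_0$ cyclic in the principal series $V'$ on which $u_f$ is a functional.

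Thus $\beta(f,\cdot)=u_f$ is an invariant pairing, and $\beta(\cdot,f_0)=\eta$. In particular $u_f$ is a distribution and $\operatorname{WF}(\beta)=\operatorname{WF}(\eta)$.

The union $\mathcal S$ of the supports of the $u_f$ is a closed union of $H'$-orbits. For an $H'$-orbit $C$ in the real flag manifold, let $\Lambda_C\subset\Sigma'$ be the moment image of its conormal bundle.

**7.1 Corollary.** *One has $\kappa\operatorname{WF}(\eta)=\{0\}\cup\bigcup_{f\in V}\mu'(\operatorname{wf}u_f)$. If $V\neq 0$, then*
$$\bigcup_{C\text{ open in }\mathcal S}\kappa\Lambda_C\ \subset\ \operatorname{WF}(\eta)\ \subset\ \bigcup_{C\subset\mathcal S}\kappa\Lambda_C.$$

*Proof.* The equality is theorem 3.3, combined with lemma 4.2. The upper bound holds because each $u_f$ is $H'$-finite.

For the lower bound, let $C$ be open in $\mathcal S$, and let $x\in C$. Some $u_f$ has $x$ in its support, and near $x$ this support lies in $C$. The microlocal Holmgren theorem [Hö, 8.5.6] puts every non-zero conormal of $C$ at $x$ into $\operatorname{wf}u_f$. ∎

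If $V$ is unitary, then $\eta$ is a distribution vector of the contragredient unitary representation $\pi$. It defines the *spherical distribution* $\Theta(\varphi)=(\pi(\varphi)\eta,\eta)$ on $G_{\mathbb R}$. This distribution plays the role of the character.

**7.2 Lemma.** *Apart from the zero vector, the wave front set of $\Theta$ at the identity is $\operatorname{WF}(\eta)$.*

*Proof.* The localized Fourier transform of $\Theta$ is $(\eta(\chi,\zeta),\eta)$, which gives one inclusion.

For the other, $\|\eta(\chi,\zeta)\|^2$ is a localized Fourier transform of $\Theta(g_1^{-1}g_2)$, evaluated at $(-\zeta,\zeta)$. It therefore decreases rapidly near any direction outside the wave front set of $\Theta$. For $D\in U(\mathfrak g)$, the vector $D\eta(\chi,\zeta)$ is a finite sum of vectors $\eta(\chi_j,\zeta)$, multiplied by polynomials in $\zeta$. So the decrease is rapid in $\tilde V^\infty$. ∎

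We turn to the discrete series. By the theorem of Oshima and Matsuki [OM], it exists only if $G_{\mathbb R}/H$ and $K_{\mathbb R}/K_{\mathbb R}\cap H$ have the same rank. In that case the $K$-finite, square integrable joint eigenfunctions are sums of functions $f$ for which $u_f$ is supported on a single closed $H'$-orbit $C$. For a given eigenvalue, let $V_C$ denote the module of such functions.

The group $K_{\mathbb R}\cap H$ acts transitively on $C$. The complexified isotropy algebra at a point of $C$ is the sum $\mathfrak q(\lambda)$ of the non-negative eigenspaces of $\operatorname{ad}\lambda$, for some
$$\lambda\in i\mathfrak k_{\mathbb R}\cap\mathfrak p'.$$
Any such $\lambda$ will do; one may take the parameter of the discrete series, placed in the chamber determined by $C$. Let $\mathfrak n(\lambda)$ be the nilradical of $\mathfrak q(\lambda)$. The *asymptotic cone* of a set consists of the limits of sequences $\epsilon_k\zeta_k$, with $\zeta_k$ in the set and $\epsilon_k\to0^+$.

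**7.3 Theorem.** *Let $V$ be a non-zero submodule of $V_C$. The wave front set of its spherical distribution at the identity, together with $0$, is the asymptotic cone of $\operatorname{Ad}(H)\lambda$. It equals*
$$\kappa\Big(\operatorname{Ad}(K_{\mathbb R}\cap H)\big(\mathfrak n(\lambda)\cap\mathfrak p\cap i\mathfrak g'_{\mathbb R}\big)\Big).$$

*Proof.* The displayed set is $\kappa\Lambda_C$. By corollary 7.1 and lemma 7.2, it is the wave front set. It remains to identify it with the asymptotic cone.

Let $\mathcal M_\lambda$ be the set of solutions of (2.2) that converge exponentially to a $U$-conjugate of $(0,-i\lambda,0)$. For such a solution put
$$\zeta(T)=T_1(0)+iT_2(0),\qquad \zeta'(T)=-T_1(0)-iT_3(0).$$
Let $\mathfrak q(T)$ be the set of initial values of bounded solutions of $\dot Z=-[iT_2,Z]$. We use the theorem of Kronheimer, Biquard and Kovalev ([Kr2, Bi, Ko]; see also [Bie, §2]). It states that $\mathcal M_\lambda$ is a manifold and that the following two maps are diffeomorphisms:

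- $\zeta$, onto $\operatorname{Ad}(G)\lambda$;
- $(\mathfrak q,\zeta')$, onto the cotangent bundle of the flag variety containing $\mathfrak q(\lambda)$, viewed as the set of pairs of a parabolic subalgebra and an element of its nilradical.

Consider the two involutions
$$T\mapsto(-\theta T_1,\theta T_2,-\theta T_3),\qquad T\mapsto(-\theta'T_1,-\theta'T_2,\theta'T_3)$$
of $\mathcal M_\lambda$. On $\zeta$ they act as $-\theta\tau$ and $-\theta'$. On $(\mathfrak q,\zeta')$ they act as $(\theta,-\theta)$ and $(\theta'\tau,-\theta'\tau)$. Let $\mathcal M^0_\lambda$ be the component of their common fixed set that contains the constant solution. The first map identifies it with $\operatorname{Ad}(H)\lambda$, and the second with the conormal bundle of $C$. Applying this to $\epsilon\lambda$, we get for every $\epsilon>0$
$$\zeta(\mathcal M^0_{\epsilon\lambda})=\epsilon\operatorname{Ad}(H)\lambda,\qquad \zeta'(\mathcal M^0_{\epsilon\lambda})=\Lambda_C.$$

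On $\mathcal M_{\epsilon\lambda}$ we have $\|T_3\|=\|T_1\|$ and $\|T_2\|^2=\|T_1\|^2+\epsilon^2\|\lambda\|^2$. Moreover $\|T\|^2$ is convex and bounded, hence non-increasing.

Now let $\epsilon_k\to0$ and $T^k\in\mathcal M^0_{\epsilon_k\lambda}$, and suppose that one of the sequences $\zeta(T^k)$, $\zeta'(T^k)$ converges. Then a subsequence of the $T^k$ converges to a bounded solution for which $\zeta$ and $\zeta'$ are nilpotent. By lemma 2.3 it lies in $\mathcal M$, so $\zeta'=\kappa\zeta$ in the limit. Since $\Lambda_C$ is closed, $\kappa$ maps the asymptotic cone of $\operatorname{Ad}(H)\lambda$ onto $\Lambda_C$. ∎

## 8. Two analytic lemmas

*Proof of 4.4.* We identify a neighborhood of $S$ in $Y$ with a neighborhood of the zero section of the normal bundle. For $x\in S$, let $P_x$ be the open ball of radius $c$ in the normal space, centered at the normal component of $Z_x$. Its support function at a conormal vector $\xi$ is $b(\mu(\xi))$. The fiber of $\Omega_s$ over $x$ is $sP_x$, up to an error $O(s^2)$.

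a) For each $\xi\in\operatorname{wf}u$ there is a smooth section $v$ of the normal bundle with $\xi(v)>0$ and $v(x)\in P_x$ for all $x$. By compactness, finitely many such sections $v_j$ and some $\epsilon>0$ give closed cones
$$\Gamma_j=\{\xi:\xi(v_j)\ge\epsilon\|\xi\|\}$$
that cover $\operatorname{wf}u$. These cones have proper convex fibers.

We use two facts from [SKK]. The sheaf of microfunctions is flabby, so $u=\sum u_j$, with hyperfunctions $u_j$ whose wave front sets lie in $\Gamma_j$. And each $u_j$ is the boundary value of a holomorphic section $F_j$ on an infinitesimal wedge, whose profile is the interior of the dual cone of $\Gamma_j$.

For small $s$, the graph $S_j(s)$ of $sv_j$ lies in this wedge, and also in $\Omega_s$. With suitable orientations,
$$u(\varphi)=\sum_j\int_{S_j(s)}F_j\,\varphi\qquad(\varphi\in I).$$
So $u$ is carried by $\Omega_s$.

b) Embed $Y$ in $\mathbb C^n$, with $S\subset\mathbb R^n$. For a unit conormal $\xi$ at $x\in S$, define
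$$\ell(z)=i\,\omega\cdot(z-x)-(z-x)^2,$$
where $\omega\in T_xS$ is chosen so that $\operatorname{Re}d\ell_x=\xi$ on $T_xY$. If $z\in\Omega_s$ lies over $x'\in S$, Taylor's formula gives
$$\operatorname{Re}\ell(z)\le-|x'-x|^2+s\,b(\mu(\xi))+Cs|x'-x|+Cs^2\le s\,b(\mu(\xi))+C's^2.$$
The constants do not depend on $\xi$.

For $s$ below some $s_0$, the right hand side is negative, uniformly for $\xi$ near the compact set of unit conormals with $\mu(\xi)\in\mathbb R^+\zeta_0$. Suppose that $u$ is carried by such an $\Omega_s$. The corresponding bound extends from $I$ to all holomorphic sections on $Y$, by density. Hence, for every $\varphi\in I$, the quantity $u(e^{\lambda\ell}\varphi)$ decreases exponentially as $\lambda\to+\infty$, uniformly for these $\xi$. By the Fourier–Bros–Iagolnitzer criterion [Sj, §6], none of them lies in $\operatorname{wf}u$. ∎

*Proof of 4.5.* The operator $\Delta$ is elliptic on $S$. So a differential operator of order $m$ has norm $O(\lambda^m)$ on the $\lambda^2$-eigenspace, for $\lambda\ge1$. The adjoint of $Z_j$ differs from $-Z_j$ by an operator of order zero.

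Let $f$ be isotypic of norm $1$, with $\lambda$ large. The vectors $Z_jf$ involve at most $d$ $K$-types $\gamma$. Their Casimir eigenvalues $\lambda_\gamma^2$ satisfy $|\lambda_\gamma-\lambda|\le C$. Put
$$m_\gamma=\sum_j\|(Z_jf)_\gamma\|^2,\qquad e_\gamma=\lambda_\gamma^2-\lambda^2.$$
Then $\sum m_\gamma=O(\lambda^2)$ and $e_\gamma=O(\lambda)$. We estimate the first two moments of $e_\gamma$.

Since $\sum Z_j^2$ commutes with $\Delta$, the operator $2\sum Z_j[\Delta,Z_j]=\sum[Z_j,[\Delta,Z_j]]$ has order two. Hence
$$\sum e_\gamma m_\gamma=\sum_j([\Delta,Z_j]f,Z_jf)=O(\lambda^2).\tag{8.1}$$

Consider a covector with moment $\zeta=\zeta_{\mathfrak k}+\zeta_{\mathfrak p}$. There the symbol of $[\Delta,Z_j]$ is a fixed non-zero multiple of $B([\zeta_{\mathfrak k},\zeta_{\mathfrak p}],Z_j)$. If $\zeta\in i\mathfrak g_{\mathbb R}$ is a non-zero nilpotent, its two semisimple components cannot commute. The system $\{[\Delta,Z_j]\}_j$ is therefore elliptic of order two, and
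$$\sum e_\gamma^2m_\gamma=\sum_j\|[\Delta,Z_j]f\|^2\ge c\lambda^4.\tag{8.2}$$

From (8.2) we get $\sum|e_\gamma|m_\gamma\ge c\lambda^3$. By (8.1), the terms with $e_\gamma<0$ contribute at least a third of this sum. The terms with $|e_\gamma|<2c_1\lambda$ contribute $O(c_1\lambda^3)$. So for a small fixed $c_1>0$,
$$\sum_{\lambda_\gamma\le\lambda-c_1}m_\gamma\ \ge\ c\lambda^2.\tag{8.3}$$

Let $\Pi$ be the projection onto the $K$-types with $\lambda_\gamma\le\lambda-c_1$, and put $\mathcal D=-\sum_jZ_j\Pi Z_j$. This operator commutes with $K_{\mathbb R}$, so it preserves the finite dimensional isotypic space containing $f$. On that space, (8.3) gives
$$\operatorname{Re}(\mathcal Df,f)\ge(c\lambda^2-C\lambda)\|f\|^2.$$
Hence $\mathcal D$ is invertible there for $\lambda>\lambda_0$, with inverse of norm $O(\lambda^{-2})$. We obtain
$$f=\sum_jZ_jf_j,\qquad f_j=-\Pi Z_j\mathcal D^{-1}f,\qquad \|f_j\|\le C\lambda^{-1}\|f\|.\tag{8.4}$$

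We may assume that $\lambda_0\ge c_1$. Let $I_0$ be the sum of the isotypic spaces with $\lambda_\gamma\le\lambda_0$. Split each $f_j$ into its isotypic components, of which there are at most $d$, and apply (8.4) again to those not in $I_0$.

Every step lowers $\lambda$ by at least $c_1$, so the process stops after at most $\lambda/c_1$ steps. A chain of $m$ steps passes through values $\lambda_1>\dots>\lambda_m>\lambda_0$, whose product is at least $c_1^m\,m!$. There are at most $d^{2m}$ such chains. This gives the asserted bound. ∎
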